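\documentclass[11pt]{article}
\usepackage[letterpaper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sl}{\mathcal S}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\one}{\mathbf 1}

\title{Strict convexity and limit shapes for the six-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2005, Sheffield showed that random surfaces with convex pair interactions have strictly convex surface tension. For the six-vertex model with weights $a,b,c$, this theory and its extensions require $c\ge\max(a,b)$, which makes the height function monotone in its boundary values. The Bethe ansatz predicts strict convexity under the weaker condition
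$$\Delta=\frac{a^2+b^2-c^2}{2ab}<1.$$
We prove this prediction. The condition $\Delta<1$ is also necessary.

It follows that for every $\Delta<1$ the height function has a deterministic limit shape under general Lipschitz boundary conditions, including domain wall boundary conditions. Moreover, the free energy is continuously differentiable in the electric field, and every interior slope carries an ergodic Gibbs measure.

In place of monotonicity we use the \emph{chain swapping} method that Chandgotia, Sheffield and Wolfram introduced for dimers in three dimensions. This settles the case $a=b$. We then use commuting transfer matrices, at the scale of large deviations, to pass to all weights with the same $\Delta$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

A \emph{height function} on $\Z^2$ is a function $h:\Z^2\to\Z$ which changes by $\pm1$ across every edge. We fix its parity by requiring $h(u)\equiv u_1+u_2 \pmod 2$. Up to an additive constant, $h$ has six possible patterns on a unit square, or \emph{plaquette}. Given $a,b,c>0$, the plaquette with lower left corner $u$ has weight
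$$
\begin{cases}
a&\text{if }|h(u+e_1+e_2)-h(u)|=2,\\
b&\text{if }|h(u+e_1)-h(u+e_2)|=2,\\
c&\text{otherwise.}
\end{cases}
$$
The \emph{six-vertex model} on a finite region gives each height function a probability proportional to the product of its plaquette weights. One recovers the usual arrows by orienting each dual edge so that the larger height is on its left.

The average gradient of a height function lies in the \emph{slope square} $\Sl=[-1,1]^2$. The \emph{surface tension} $\sigma(s)$ is defined so that the height functions on an $n\times n$ box which stay near a plane of slope $s$ have total weight roughly $e^{-n^2\sigma(s)}$. On a large region, a random height function is close to some minimizer of $\int\sigma(\nabla g)$. To conclude that there is a single \emph{limit shape}, one needs $\sigma$ to be strictly convex. This paper determines exactly when it is.

\subsection{Background}

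The model was solved by Lieb \cite{Lieb}, and in an electric field by Sutherland, Yang and Yang \cite{SYY}. Bethe ansatz calculations \cite{SYY,Nolden,BS} lead to the prediction that $\sigma$ is strictly convex when $\Delta<1$; see \cite{Res} for an account. This prediction underlies the variational theory of six-vertex limit shapes \cite{ZJ,Res,RS}. The calculations rely on unproved assumptions about complex Bethe roots. The rigorous analysis in \cite{DKKMT} treats zero horizontal field, and so sees only a one-parameter family of slopes.

At $\Delta=0$ the model is equivalent to a planar dimer model. For domino tilings, Cohn, Kenyon and Propp \cite{CKP} proved strict convexity from an explicit formula. Sheffield \cite{She} found a proof by \emph{cluster swapping} that needs no formula, and Lammers and Tassy \cite{LT} extended the result to monotone Lipschitz models. For the six-vertex model, the outcome is strict convexity when
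$$c\ge\max(a,b).$$
To our knowledge this is the largest range in which it was known. It contains all weights with $\Delta\le0$, some weights with $0<\Delta\le1/2$, and none with $\Delta>1/2$. In the ferroelectric regime $\Delta>1$ strict convexity fails, and Aggarwal \cite{Agg} proved that an open set of slopes carries no ergodic Gibbs measure.

\subsection{Main results and methods}

\begin{thm}[See Theorem \ref{thm:main} and Proposition \ref{prop:ferro}]
The surface tension is strictly convex on $\Int(\Sl)$ if and only if $\Delta<1$.
\end{thm}

The table summarizes the three regimes.
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
weights & monotone & $\sigma$ strictly convex\\
\hline
$c\ge\max(a,b)$ & yes & yes \cite{She,LT}\\
\hline
$|a-b|<c<\max(a,b)$ & no & yes (this paper)\\
\hline
$c\le|a-b|$, i.e.\ $\Delta\ge1$ & no & no\\
\hline
\end{tabular}
\end{center}

\begin{thm}[See Theorem \ref{thm:shape}]
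Let $\Delta<1$. Fix a bounded region and a sequence of boundary conditions converging after rescaling to a Lipschitz function. Then $\int\sigma(\nabla g)$ has a unique minimizer with these boundary values. The probability that the rescaled height function at mesh size $1/N$ differs from it by more than $\epsilon$ is exponentially small in $N^2$.
\end{thm}

\begin{cor}[See Corollary \ref{cor:gibbs}]
If $\Delta<1$, the free energy is a $C^1$ function of the electric field, and there is an ergodic Gibbs measure of every slope in $\Int(\Sl)$.
\end{cor}

The proof of strict convexity has two steps.

The first is chain swapping. Chandgotia, Sheffield and Wolfram \cite{CSW} superimpose two dimer configurations of different mean currents and exchange them along a random set of infinite paths. This preserves entropy, so it takes entropy maximizers to entropy maximizers. A patching argument shows that the result cannot be Gibbs, which is a contradiction. The method was designed for a model with no height function, and it never compares heights. This is why it can replace monotonicity here.

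In the six-vertex model two paths of disagreement can meet at a plaquette, and swapping just one of them changes the weight. We repair this by pairing the four sides of such a plaquette at random, with crossings allowed. The device comes from approximate counting, where it is McQuillan's \emph{winding} \cite{McQ}; Cai, Liu and Lu \cite{CLL} applied it to the six-vertex model. It works when $a^2,b^2,c^2$ satisfy the triangle inequalities. In particular it works for $a=b$ and every $0\le\Delta<1$.

The second step reaches the remaining weights. Here is a sketch.
\begin{enumerate}
\item Suppose $\sigma$ is affine on a segment. On a long cylinder, a flat height profile can then be turned into a wavy one at almost no excess cost.
\item Put a block of rows with $a=b$, and with the same $\Delta$, underneath. The two blocks together still turn the flat profile into the wavy one at almost no excess cost.
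\item The transfer matrices commute, so the blocks can be exchanged. Now the block with $a=b$ must end at the wavy profile. By the first step this has a definite cost, a contradiction.
\end{enumerate}
Reshetikhin and Sridhar \cite{RS} showed that commuting transfer matrices correspond to commuting flows of limit shapes, taking smoothness and convexity properties of $\sigma$ as given. Our argument uses the commutation to prove strict convexity, and assumes no regularity.

\subsection{Outline of paper}

Section \ref{sec:prelim} defines $\sigma$ and proves the variational principle in the form we need. This material is standard \cite{CKP,She,LT}; we give proofs to make clear that monotonicity is not used. Section \ref{sec:swap} contains the chain swapping argument, and Section \ref{sec:transfer} extends its conclusion to general weights. Section \ref{sec:cons} derives the consequences, and Section \ref{sec:open} lists some open problems.

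\section{Preliminaries}\label{sec:prelim}

In this section $a,b,c>0$ are arbitrary. Constants $C$ and implied constants may depend on them.

\subsection{Height functions and surface tension}

We write $\|\cdot\|$ for the $\ell^1$ norm, and \emph{Lipschitz} always means $1$-Lipschitz for this norm. A height function on $A\subset\Z^2$ is a Lipschitz function $h:A\to\Z$ with $h(u)\equiv u_1+u_2\pmod2$. It extends to a height function on $\Z^2$ by
\begin{equation}\label{eq:ext}
u\mapsto\min_{v\in A}\big(h(v)+\|u-v\|\big).
\end{equation}
For Lipschitz $g:\R^2\to\R$, let $[g]_N(u)$ be the largest integer that is at most $Ng(u/N)$ and has the parity of $u_1+u_2$. This is a height function. We write $k_N\to g$ if $k_N(u)/N-g(u/N)\to0$ uniformly for $u/N$ in bounded sets. We also set $\nabla h(u)=(h(u+e_1)-h(u),\,h(u+e_2)-h(u))$.

Let $\Lambda_n=\{0,\dots,n\}^2$, and let $w(h)$ be the product of the weights of its $n^2$ plaquettes. A height function on $\Lambda_n$ is \emph{$\delta$-flat with slope $s$} if $|h(u)-s\cdot u-z|\le\delta n$ on $\Lambda_n$ for some constant $z$.

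\begin{definition}
Let $W_n(s,\delta)$ be the total weight of the $\delta$-flat height functions with slope $s$ and $h(0)=0$. The \emph{surface tension} is
$$\sigma(s)=-\lim_{\delta\downarrow0}\limsup_{n\to\infty}n^{-2}\log W_n(s,\delta),\qquad s\in\Sl.$$
\end{definition}

The function $\sigma$ is bounded. It is lower semicontinuous because $W_n(s',\delta)\le W_n(s,\delta+\|s-s'\|)$. The weights are preserved by $h\mapsto-h$ and by exchanging the two coordinates. These symmetries permute the four edges of $\Sl$ transitively. An \emph{open edge} of $\Sl$ is an edge without its endpoints.

\begin{lemma}\label{lem:edge}
Let $\ell(y)=\frac{1+y}2\log a+\frac{1-y}2\log b$.
\begin{enumerate}
\item If $h$ is $\delta$-flat with slope $(1,y)$, then $\log w(h)=n^2(\ell(y)+O(\delta))$. Moreover $\sigma(1,y)=-\ell(y)$.
\item If $|y|<1$, then $L\big(\sigma(1-2/L,y)-\sigma(1,y)\big)\to-\infty$ as the integer $L$ tends to infinity. In particular, $\sigma$ has no subgradient at any point of an open edge.
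\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call a horizontal edge with increment $-1$ a \emph{descent}. Each row has at most $\delta n$ descents. A plaquette without a descent has the same increment on both vertical sides. Its weight is $a$ if this increment is $+1$, and $b$ otherwise. The vertical increments in each column add up to $n(y+O(\delta))$, which gives the formula for $w(h)$. Since $h$ is determined by its descents and its first column, there are $\exp(o_\delta(1)n^2)$ choices for $h$.

(2) Put $\theta=(1-y)/2$ and $\alpha=\min(\theta,1-\theta)$. For $i,j\in\Z$ choose any integer
$$p_{i,j}\in\big[iL-j\theta L,\ iL-j\theta L+\alpha L\big).$$
Then $p_{i,j+1}<p_{i,j}<p_{i+1,j+1}$. This interlacing shows that
$$h(u)=u_1+u_2-2\max\{i:p_{i,u_2}<u_1\}$$
is a height function. It is within $O(1)$ of $(1-2/L)u_1+yu_2$, so by (1) its weight on $\Lambda_n$ is $\exp(n^2(\ell(y)+O(1/L)))$ for large $n$. There are $n^2/L+O(n)$ descents in $\Lambda_n$, each with at least $\alpha L-1$ possible positions. Hence
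$$\sigma(1-2/L,y)\le\sigma(1,y)-\frac{\log(\alpha L-1)-C}{L}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:local}
For $s\in\Sl$ and $\epsilon>0$ there is $\delta>0$ such that the following hold for all large $n$.
\begin{enumerate}
\item $W_n(s,\delta)\le\exp(-n^2(\sigma(s)-\epsilon))$.
\item If $k$ is $\delta$-flat with slope $s$, the height functions that agree with $k$ on the boundary of $\Lambda_n$ have total weight at least $\exp(-n^2(\sigma(s)+\epsilon))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the definition of $\sigma$. If $s\in\partial\Sl$, then $k$ itself has enough weight for (2), by Lemma \ref{lem:edge}.

Suppose $\eta:=1-\max(|s_1|,|s_2|)>0$, and let $k$ be within $\delta n$ of $s\cdot u+z$. Take $\delta_1$ small, and then $m$ large with $W_m(s,\delta_1)\ge\exp(-m^2(\sigma(s)+\epsilon/2))$. Pack $\Lambda_n$ with boxes $v+\Lambda_m$, where $v_1+v_2$ is even. Keep them at distance at least $(4\delta_1m+2)/\eta$ from each other and at least $(\delta n+2\delta_1m+1)/\eta$ from the boundary.

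In each box place any function counted by $W_m(s,\delta_1)$, plus an even integer within $1$ of $s\cdot v+z$. The spacing ensures that these pieces and the boundary values of $k$ together form a Lipschitz function. It extends by \eqref{eq:ext}. The boxes miss a fraction $O((\delta+\delta_1+1/m)/\eta)+o(1)$ of the plaquettes, which gives (2).
\end{proof}

\subsection{The variational principle}

Let $D\subset\R^2$ be a bounded open set whose boundary has zero area. For a height function $k$ on $\Z^2$, let $\Omega_N(k)$ be the set of height functions on $\Z^2$ that agree with $k$ outside $ND$. The weight of $h\in\Omega_N(k)$ is the product over plaquettes with a corner in $ND$, and $Z_N(k)$ is the total weight. For Lipschitz $\varphi:\R^2\to\R$, let $\mathcal A(\varphi)$ be the set of Lipschitz functions equal to $\varphi$ outside $D$. It is compact in the uniform norm. Write
$$I(g)=\int_D\sigma(\nabla g).$$

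\begin{prop}\label{prop:ldp}
Let $k_N\to\varphi$ and $g\in\mathcal A(\varphi)$. Let $Z_N(g,\delta)$ be the total weight of the $h\in\Omega_N(k_N)$ with $|h(u)-Ng(u/N)|\le\delta N$ on $ND$. Then
$$\lim_{\delta\downarrow0}\limsup_{N\to\infty}N^{-2}\log Z_N(g,\delta)=\lim_{\delta\downarrow0}\liminf_{N\to\infty}N^{-2}\log Z_N(g,\delta)=-I(g).$$
\end{prop}

\begin{proof}
Fix $\epsilon>0$. Almost every $p\in D$ is a point of differentiability of $g$ and a Lebesgue point of $\sigma(\nabla g)$. Let $\delta(p)$ be given by Lemma \ref{lem:local} for the slope $\nabla g(p)$. On every small enough square centred at $p$, of side $r$, the function $g$ is within $\delta(p)r/4$ of its tangent plane, and the average of $\sigma(\nabla g)$ is within $\epsilon$ of $\sigma(\nabla g(p))$. By Vitali's covering theorem, finitely many disjoint squares $Q_j\subset D$ of this kind cover all but area $\epsilon$ of $D$. They can be taken as small as we like.

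For the upper bound, take $\delta$ small given the $Q_j$. Every $h$ counted by $Z_N(g,\delta)$ is flat on the largest lattice box in each $NQ_j$, so Lemma \ref{lem:local}(1) applies there. The remaining $O(\epsilon N^2)$ edges and plaquettes contribute a factor of at most $e^{C\epsilon N^2}$.

For the lower bound, fix $\delta$ and take the $Q_j$ much smaller than $\delta$. Let $k_N^-$ and $k_N^+$ be the least and greatest elements of $\Omega_N(k_N)$. Formula \eqref{eq:ext} and its analogue for $k_N^-$ give $k_N^--o(N)\le[g]_N\le k_N^++o(N)$ on $ND$. So the pointwise median $h_N$ of $k_N^-,[g]_N,k_N^+$ belongs to $\Omega_N(k_N)$ and satisfies $h_N\to g$. Now vary $h_N$ inside each box, keeping its values on the boundary of the box. All the resulting functions are counted by $Z_N(g,\delta)$. By Lemma \ref{lem:local}(2), their total weight is at least $\exp(-N^2(I(g)+C\epsilon))$, where $C$ may depend on $D$.
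\end{proof}

\begin{cor}\label{cor:vp}
The function $\sigma$ is convex, and $I$ is lower semicontinuous on $\mathcal A(\varphi)$. If $k_N\to\varphi$, then
$$\lim_{N\to\infty}N^{-2}\log Z_N(k_N)=-\min_{g\in\mathcal A(\varphi)}I(g).$$
\end{cor}

\begin{proof}
Let $s=\lambda s'+(1-\lambda)s''$. Take $g(p)=s\cdot p+\chi((s'-s'')\cdot p)$, where $\chi$ is a periodic sawtooth with slopes $1-\lambda$ and $-\lambda$. As the period tends to zero, $g$ tends uniformly to $s\cdot p$, and $\nabla g$ equals $s'$ and $s''$ on limiting fractions $\lambda$ and $1-\lambda$ of the unit square. The lower bound in Proposition \ref{prop:ldp} gives $\sigma(s)\le\lambda\sigma(s')+(1-\lambda)\sigma(s'')$.

Convexity and lower semicontinuity of $\sigma$ imply lower semicontinuity of $I$. The last claim follows by covering $\mathcal A(\varphi)$ with finitely many small balls.
\end{proof}

\subsection{Free energy and equilibrium measures}

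The \emph{free energy} in the electric field $\xi\in\R^2$ is
$$P(\xi)=\lim_{n\to\infty}n^{-2}\log\sum_{h}w(h)\exp\Big(\xi\cdot\sum_u\nabla h(u)\Big).$$
Here $h$ ranges over height functions on $\Lambda_n$ with $h(0)=0$, and $u$ over lower left corners of plaquettes. We have
\begin{equation}\label{eq:legendre}
P(\xi)=\max_{s\in\Sl}\big(\xi\cdot s-\sigma(s)\big).
\end{equation}
The inequality $\ge$ follows from the definition of $\sigma$. For $\le$, note that there are only $e^{O(n)}$ boundary conditions, and that the field term depends only on the boundary condition. Choose the one with the largest contribution, pass to a subsequence along which it converges, and apply Corollary \ref{cor:vp}.

\begin{lemma}\label{lem:dual}
If $s',s''$ are distinct elements of the subdifferential $\partial P(\xi)$, then $(s'+s'')/2\in\Int(\Sl)$. Moreover, $\sigma$ is strictly convex on $\Int(\Sl)$ if and only if $P$ is differentiable everywhere.
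\end{lemma}

\begin{proof}
By \eqref{eq:legendre} and convex duality, $\partial P(\xi)$ is the convex set of slopes at which $\xi$ is a subgradient of $\sigma$. The function $\sigma$ is affine on this set. By Lemma \ref{lem:edge}(2), the set misses the open edges. A midpoint of two distinct slopes is not a corner, so it must be interior. This proves the first claim and the ``only if'' part of the second. Conversely, if $\sigma$ is affine on a segment in $\Int(\Sl)$ and $\xi$ is a subgradient at its midpoint, then $\partial P(\xi)$ contains the segment.
\end{proof}

We use the following classical results, for which see \cite[Chapters 3 and 4]{Rue}. We write $\ent(\mu)$ for entropy per site.

\begin{thm}[Variational principle and Lanford--Ruelle theorem]\label{thm:LR}
Let $X$ be a $\Z^2$ shift of finite type, and let $F:X\to\R$ depend on finitely many sites. The pressure of $F$ is the maximum of the upper semicontinuous function $\ent(\mu)+\mu(F)$ over translation-invariant probability measures on $X$. The maximizers are called \emph{equilibrium measures}. Almost every ergodic component of an equilibrium measure is an equilibrium measure, and every equilibrium measure is a Gibbs measure for $F$.
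\end{thm}

The Gibbs property gives positive conditional probability to every admissible way of filling a finite set. This has the following consequence.
\begin{quote}
(G) If a property holds almost surely under an equilibrium measure, then almost surely it holds for every element of $X$ that differs from the sample at finitely many sites.
\end{quote}

The gradients of height functions form a shift of finite type. The pressure of
$$F=\log(\text{weight of the plaquette at }0)+\xi\cdot\nabla h(0)$$
is $P(\xi)$. The \emph{slope} of an invariant measure is $s(\mu)=\mu(\nabla h(0))$. The slope of an equilibrium measure for $\xi$ belongs to $\partial P(\xi)$.

\begin{lemma}\label{lem:two}
If $P$ is not differentiable at $\xi$, there are ergodic equilibrium measures $\mu_1,\mu_2$ for $\xi$ with $s(\mu_1)\ne s(\mu_2)$.
\end{lemma}

\begin{proof}
Choose a direction $e$ in which the one-sided derivatives of $P$ at $\xi$ differ. Take weak limits of equilibrium measures for $\xi+te$ as $t\downarrow0$ and as $t\uparrow0$. By upper semicontinuity they are equilibrium measures for $\xi$, and their slopes have different $e$-components. Now pass to ergodic components.
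\end{proof}

\section{Chain swapping for isotropic weights}\label{sec:swap}

Throughout this section $a=b=1$ and $0<c\le\sqrt2$. Then $\Delta=1-c^2/2$ ranges over $[0,1)$. Our goal is to show that $\sigma$ is strictly convex (Theorem \ref{thm:iso}). We first set up a swap that preserves weights. After that we follow the strategy of \cite{CSW}.

\subsection{Decorated pairs}

Let $h_1,h_2$ be height functions on $\Z^2$, considered up to additive constants. The function $f=(h_1-h_2)/2$ has increments in $\{0,\pm1\}$. A dual edge is a \emph{disagreement edge} if it crosses a nonzero increment of $f$. We orient it so that the larger value of $f$ is on its left. At each plaquette, the numbers of incoming and outgoing disagreement edges are equal.

Call a plaquette \emph{full} if it has four disagreement edges. There $h_1$ and $h_2$ have opposite increments, so they have the same weight type. The four sides can be paired in three ways:
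\begin{itemize}
\item $\mathsf X$ pairs opposite sides;
\item $\mathsf T_1$ pairs left with bottom, and top with right;
\item $\mathsf T_2$ pairs left with top, and bottom with right.
\end{itemize}
A pairing is \emph{admissible} if each pair consists of one incoming and one outgoing edge. By inspection, the admissible pairings are as follows.
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
type & incoming sides & admissible pairings\\
\hline
$a$ & left and top, or bottom and right & $\mathsf X,\mathsf T_1$\\
\hline
$b$ & left and bottom, or top and right & $\mathsf X,\mathsf T_2$\\
\hline
$c$ & two opposite sides & $\mathsf T_1,\mathsf T_2$\\
\hline
\end{tabular}
\end{center}
Give the pairings the weights
$$p(\mathsf X)=1-c^2/2,\qquad p(\mathsf T_1)=p(\mathsf T_2)=c^2/2.$$
If $c=\sqrt2$, we forbid $\mathsf X$. In the three rows of the table, the admissible weights add up to $1$, $1$ and $c^2$. In each case this is the product of the plaquette weights of $h_1$ and $h_2$.

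\begin{definition}
A \emph{decorated pair} consists of the gradients of $h_1$ and $h_2$, together with an admissible pairing at every full plaquette. The \emph{decorated weight} of a plaquette is the weight of its pairing if it is full, and the product of its weights in $h_1$ and $h_2$ otherwise.
\end{definition}

Decorated pairs form a shift of finite type. For a field $\xi$, consider the function
$$\widetilde F=\log(\text{decorated weight of the plaquette at }0)+\xi\cdot\big(\nabla h_1(0)+\nabla h_2(0)\big).$$
Summing over pairings shows that its pressure is $2P(\xi)$.

The pairings split the disagreement edges into oriented \emph{chains}, each of which is closed or bi-infinite. To \emph{swap} a chain is to exchange the increments of $h_1$ and $h_2$ across all of its edges. This reverses the chain.

\begin{lemma}\label{lem:swap}
Swapping any collection of chains produces a decorated pair. It preserves the decorated weight of every plaquette and the gradient of $h_1+h_2$.
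\end{lemma}

\begin{proof}
A chain enters and leaves each plaquette equally often, so the new increments still add up to zero around each plaquette. If a plaquette has two disagreement edges, they lie on the same chain, and swapping that chain exchanges the two local patterns. If a plaquette is full, it stays full, and its pairing stays admissible. The claim about $h_1+h_2$ holds edge by edge.
\end{proof}

\subsection{Drift of a chain}

Let $(v_k)_{k\in\Z}$ be the successive plaquette centres on a chain, listed periodically if the chain is closed. If $(v_k-v_0)/k$ has the same limit as $k\to+\infty$ and as $k\to-\infty$, we call this limit the \emph{drift}. For a disagreement edge $e$, let $t(e)$ be its unit direction vector and $d(e)$ the drift of its chain. Let $\mathcal E_0$ be the set of disagreement edges among the two dual edges that cross $\{0,e_1\}$ and $\{0,e_2\}$. Note that
\begin{equation}\label{eq:flow}
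\sum_{e\in\mathcal E_0}t(e)=\big(f(e_2)-f(0),\ f(0)-f(e_1)\big),
\end{equation}
which is a rotation of $\nabla f(0)$.

\begin{lemma}\label{lem:drift}
Under any translation-invariant measure on decorated pairs, almost surely every chain has a drift. For every Borel set $U\subset\R^2$ and every translation-invariant event $A$,
$$\E\Big[\one_A\sum_{e\in\mathcal E_0}t(e)\one_{d(e)\in U}\Big]=\E\Big[\one_A\sum_{e\in\mathcal E_0}d(e)\one_{d(e)\in U}\Big].$$
\end{lemma}

\begin{proof}
Consider the finite measure on configurations with a marked edge $e\in\mathcal E_0$. Move the mark one step along its chain, and translate so that it is again in $\mathcal E_0$. The map sending an edge to its successor is a bijection which commutes with translations. Hence this transformation is invertible and preserves the measure. Apply Birkhoff's theorem to $t(e)$, in both time directions.
\end{proof}

\subsection{The swapped measure}

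Let $\mu_1,\mu_2$ be ergodic equilibrium measures for the same field $\xi$, and put $s=(s(\mu_1)+s(\mu_2))/2$. Sample $h_1$ and $h_2$ from them independently. Choose the pairings independently, with probabilities proportional to $p$ among the admissible ones. Call the resulting law $\nu$.

Next, swap each chain of nonzero drift with probability $1/2$, independently. The law $\nu'$ of the result $(h_1',h_2')$ is translation invariant. We call it the \emph{swapped measure}.

\begin{prop}\label{prop:equil}
Both $\nu$ and $\nu'$ are equilibrium measures for $\widetilde F$.
\end{prop}

\begin{proof}
Condition on $h_1,h_2$ and consider a full plaquette. The entropy of its pairing, plus the mean of $\log p$, equals the logarithm of the sum of the admissible weights. That sum is the product of the two plaquette weights. Therefore
$$\ent(\nu)+\nu(\widetilde F)=\sum_{i=1,2}\big(\ent(\mu_i)+\mu_i(F)\big)=2P(\xi).$$

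Lemma \ref{lem:swap} gives $\nu'(\widetilde F)=\nu(\widetilde F)$. In a box of side $n$, the configurations before and after swapping differ only on pieces of infinite chains. Each such piece reaches the boundary of the box, so each configuration determines the other up to $2^{O(n)}$ possibilities. Hence $\ent(\nu')=\ent(\nu)$.
\end{proof}

Let $B_n=[-n,n]^2$, and normalize $h_1'(0)=h_2'(0)=0$.

\begin{lemma}\label{lem:flat}
For $i=1,2$, we have $n^{-1}\max_{u\in B_n\cap\Z^2}|h_i'(u)-s\cdot u|\to0$ in probability.
\end{lemma}

\begin{proof}
We first show that the average of $\nabla h_i'$ over a box of side $n$ tends to $s$ in probability. The average of $\nabla(h_1'+h_2')=\nabla(h_1+h_2)$ tends to $2s$ by ergodicity of $\mu_1$ and $\mu_2$. By \eqref{eq:flow}, it remains to show that after swapping, the sum of $t(e)$ over the box is $o(n^2)$.

The edges with $d(e)=0$ contribute $o(n^2)$, by the ergodic theorem and Lemma \ref{lem:drift} with $U=\{0\}$. Given the original configuration, the other chains contribute independent terms of mean zero. Let $m_n(e)$ be the number of edges on the chain through $e$ within distance $4n$ of $e$. By translation invariance, the second moment of their total contribution is at most
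$$Cn^2\,\E\sum_{e\in\mathcal E_0}m_n(e)\one_{d(e)\ne0}.$$
We always have $m_n(e)\le Cn^2$, and $m_n(e)=O(n)$ almost surely when $d(e)\ne0$. By dominated convergence the second moment is $o(n^4)$, as required.

For fixed $\delta$, the same convergence holds on each square of a grid of mesh $\delta n$ in $B_n$. A Lipschitz function on $[-1,1]^2$ whose average gradient is close to $s$ on every square of a fine grid is uniformly close to a plane of slope $s$, by Arzel\`a--Ascoli. This proves the lemma.
\end{proof}

\subsection{Patching and strict convexity}

We now show that the Gibbs property leaves no room for drifting chains. The idea is to remove all disagreements from most of a large box. The drifting chains must still get from one side to the other, and too few edges remain to carry them.

\begin{prop}\label{prop:nodrift}
If $s\in\Int(\Sl)$, then $\nu'$-almost surely every chain has zero drift.
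\end{prop}

\begin{proof}
Call a chain \emph{positive} if the first coordinate of its drift is positive. Let $\mathcal L$ be the vertical axis. Let $\Phi_n$ be the number of crossings of $\mathcal L\cap B_n$ by positive chains, counted with sign $+1$ from left to right and $-1$ from right to left. Then $|\Phi_n|\le2n$, and Lemma \ref{lem:drift} gives
\begin{equation}\label{eq:rho}
\E\,\Phi_n=2n\rho,\qquad\text{where }\rho=\E\sum_{e\in\mathcal E_0}\max(d_1(e),0).
\end{equation}
We will show that $\rho=0$. Fix a small $\delta>0$.

\medskip\noindent\textit{Step 1: patching.} Let $\eta=1-\max(|s_1|,|s_2|)>0$ and $m=\lfloor(1-\delta)n\rfloor$. By Lemma \ref{lem:flat}, with probability $1-o(1)$ both $h_1'$ and $h_2'$ are within $\eta\delta n/2$ of $s\cdot u$ on $B_n$. On this event, for lattice points $u\in B_m$ and $v\in\partial B_n$,
$$|h_2'(u)-h_1'(v)|\le(1-\eta)\|u-v\|+\eta\delta n\le\|u-v\|.$$
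By \eqref{eq:ext}, there is a height function $h_1''$ which equals $h_2'$ on $B_m$ and equals $h_1'$ on and outside $\partial B_n$. Decorate $(h_1'',h_2')$ by keeping the pairings outside $B_n$ and choosing any admissible ones inside.

This is a finite modification of the sample. By Proposition \ref{prop:equil}, property (G) and Lemma \ref{lem:drift}, almost surely all of its chains have a drift. Let $\Phi_n''$ be the analogue of $\Phi_n$ for the modified pair. There are no disagreements in $B_m$, so
\begin{equation}\label{eq:small}
|\Phi_n''|\le2\delta n+2.
\end{equation}

\noindent\textit{Step 2: a conserved quantity.} Outside $B_n$, the chains that meet the box split into \emph{arcs}, which leave the box and return, and \emph{rays}, which come from infinity or go to infinity. The arcs and rays are the same for both pairs.

Whether an infinite chain is positive can be read off from either of its rays. Thus, in both pairs, each positive chain meeting $B_n$ consists of a positive incoming ray, a finite middle part, and a positive outgoing ray. Every positive ray is used exactly once. A positive chain crosses $\mathcal L$ finitely often, with signed total $1$. It follows that the total signed number of crossings made by the middle parts equals the number of positive incoming rays, minus the signed number of crossings made by all positive rays. This quantity is the same for both pairs.

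A middle part consists of pieces inside $B_n$ and of arcs. The signed number of crossings of an arc is $0$ or $\pm1$. If $A_n$ is the number of arcs that cross $\mathcal L$, we conclude that
\begin{equation}\label{eq:cons}
|\Phi_n-\Phi_n''|\le2A_n.
\end{equation}

\noindent\textit{Step 3: few arcs cross the axis.} Suppose a chain leaves $B_n$ through an edge $e$ on one of its sides. Let $\tau(e)\le\infty$ be the number of steps until it next crosses the infinite line containing that side. If $e$ begins an arc, then $\tau(e)<\infty$.

Suppose $e$ is at distance more than $2\delta n$ from $\mathcal L$ and from the corners, and that $\tau(e)\le\delta n$. Then the chain re-enters the box at that crossing, without having met $\mathcal L$. Therefore
$$A_n\le C\delta n+\#\{e:\delta n<\tau(e)<\infty\}.$$
Up to translation there are four kinds of exiting edge. For each kind, the probability that $\delta n<\tau(e)<\infty$ tends to zero. So $\E A_n\le C\delta n+o(n)$.

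\medskip
Combining this with \eqref{eq:rho}, \eqref{eq:small} and \eqref{eq:cons} gives $2n\rho\le C\delta n+o(n)$. Since $\delta$ is arbitrary, $\rho=0$, and almost surely no chain is positive. The same argument applies to the other three coordinate directions.
\end{proof}

\begin{thm}\label{thm:iso}
If $a=b=1$ and $0<c\le\sqrt2$, then $\sigma$ is strictly convex on $\Int(\Sl)$.
\end{thm}

\begin{proof}
Suppose not. By Lemmas \ref{lem:dual} and \ref{lem:two}, some field has ergodic equilibrium measures $\mu_1,\mu_2$ with distinct slopes, and the midpoint of these slopes is in $\Int(\Sl)$. By Proposition \ref{prop:nodrift}, all chains have zero drift under $\nu'$. Swapping only changes the signs of drifts, so the same is true under $\nu$. Lemma \ref{lem:drift} and \eqref{eq:flow} then give $\nu(\nabla f(0))=0$. This says that $s(\mu_1)=s(\mu_2)$, a contradiction.
\end{proof}

\section{From isotropic to general weights}\label{sec:transfer}

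In this section we show that strict convexity depends on the weights only through $\Delta$ (Proposition \ref{prop:transfer}). Together with Theorem \ref{thm:iso}, this proves the main result.

\subsection{Transfer matrices}

Fix a rational $x\in(-1,1)$ and a number $H\in\R$. We let $N\to\infty$ through even integers for which $xN$ is also an even integer. Consider height functions on the cylinder, meaning those with $h(u+Ne_1)=h(u)+xN$. The increments along one period of a row form a vector $\omega\in\{\pm1\}^N$ with sum $xN$.

Define the \emph{transfer matrix} by
$$T(\omega,\omega')=\sum w\cdot\exp\Big(H\sum_{i=0}^{N-1}\big(h(i,1)-h(i,0)\big)\Big).$$
The outer sum is over height functions on rows $0$ and $1$ of the cylinder with $h(0,0)=0$ and with row increments $\omega$ and $\omega'$. The factor $w$ is the product of the $N$ plaquette weights between the rows. This is the usual row-to-row transfer matrix in a horizontal field, restricted to a fixed number of up arrows.

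\begin{thm}[{\cite[Chapter 9]{Bax}, \cite{Res}}]\label{thm:YB}
If two triples of weights have the same $\Delta$, then their transfer matrices with the same $N$, $x$ and $H$ commute.
\end{thm}

\begin{rem}
Baxter's treatment has $H=0$. The field does not affect the proof, because the matrix that intertwines two rows in the Yang--Baxter equation conserves the sum of the two horizontal arrows, and so commutes with the field factor.
\end{rem}

For an integer $t\ge1$, let $\mathcal C_t$ be the set of Lipschitz functions on $[0,1]\times[0,t]$ with $g(1,\cdot)=g(0,\cdot)+x$. Put
$$\mathcal F(g)=\int_{[0,1]\times[0,t]}\big(H\,\partial_2g-\sigma(\nabla g)\big),\qquad \phi=\max_{|y|\le1}\big(Hy-\sigma(x,y)\big).$$
The mean of $\partial_1g$ is $x$, so Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\mathcal F(g)\le t\phi\qquad\text{for all }g\in\mathcal C_t.
\end{equation}

\begin{lemma}\label{lem:cyl}
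\begin{enumerate}
\item Let $g\in\mathcal C_t$, and let $\omega_N,\omega_N'$ be the increments of $[g]_N$ on rows $0$ and $tN$. Then
$$\liminf_N N^{-2}\log T^{tN}(\omega_N,\omega_N')\ge\mathcal F(g).$$
\item For any sequences $\omega_N,\omega_N'$, there is $g\in\mathcal C_t$ with
$$\limsup_N N^{-2}\log T^{tN}(\omega_N,\omega_N')\le\mathcal F(g).$$
If the rescaled partial sums of $\omega_N'$ converge uniformly to a function $\zeta$ on $[0,1]$, then $g$ can be chosen so that $g(\cdot,t)-\zeta$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
An entry of $T^{tN}$ is a weighted sum over height functions on $[0,N]\times[0,tN]$ with $h(0,0)=0$ and $h(N,\cdot)=h(0,\cdot)+xN$. The field factor depends only on the top and bottom rows. If the rescaled boundary values converge to those of $g$, this factor is $\exp(N^2\int H\partial_2g+o(N^2))$.

For (1), keep only the terms with the boundary values of $[g]_N$, up to a constant, and apply Corollary \ref{cor:vp} to the rectangle. For (2), choose the boundary values with the largest contribution among the $e^{O(N)}$ possibilities. Pass to a subsequence which realizes the $\limsup$ and along which they converge, and apply Corollary \ref{cor:vp} again.
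\end{proof}

\subsection{Strict convexity for all \texorpdfstring{$\Delta<1$}{Delta<1}}

\begin{prop}\label{prop:transfer}
Let $\sigma$ and $\sigma'$ be the surface tensions of two triples of positive weights with the same $\Delta$. If $\sigma'$ is strictly convex on $\Int(\Sl)$, then so is $\sigma$.
\end{prop}

\begin{proof}
Suppose $\sigma$ is affine on a segment in $\Int(\Sl)$. Exchanging the coordinates if necessary, we may assume that the segment is not vertical. We can then find a point $(x,y)$ with $x$ rational, and numbers $\kappa,\lambda\in\R$ and $p_0>0$, such that
$$(x+p,y+\kappa p)\in\Int(\Sl),\qquad\sigma(x+p,y+\kappa p)=\sigma(x,y)+\lambda p\qquad\text{for }|p|\le2p_0.$$
Let $H$ be the \emph{right} derivative of $\sigma(x,\cdot)$ at $y$. Define $T,\mathcal F,\phi$ using this $x$ and $H$, and let $T',\mathcal F',\phi'$ be their analogues for the second triple of weights. Since $H$ is a subgradient of $\sigma(x,\cdot)$ at $y$, we have $\phi=Hy-\sigma(x,y)$. Finally, set
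$$\psi(X)=p_0\operatorname{dist}(X,\Z).$$

\medskip\noindent\textit{Step 1: waves are cheap for $\sigma$.} For $|p|\le p_0$ and small $q\ge0$, convexity gives
\begin{equation}\label{eq:cheap}
\begin{aligned}
\sigma(x+p,y+\kappa p+q)&\le\tfrac12\sigma(x+2p,y+2\kappa p)+\tfrac12\sigma(x,y+2q)\\
&=\sigma(x,y)+\lambda p+Hq+o(q),
\end{aligned}
\end{equation}
where the error does not depend on $p$. For a large integer $t$, define
$$g_t(X,Y)=xX+yY+\frac Yt\,\psi(X+\kappa Y)\qquad\text{on }[0,1]\times[0,t].$$
Its gradient is $(x+p,y+\kappa p+q)$, where
$$p=\frac Yt\psi'(X+\kappa Y),\qquad q=\frac1t\psi(X+\kappa Y)\in[0,p_0/t].$$
So $g_t\in\mathcal C_t$ for large $t$. The integral of $p$ over each horizontal line is zero. Hence \eqref{eq:cheap} gives
\begin{equation}\label{eq:step1}
\mathcal F(g_t)\ge t\phi-\epsilon_t,\qquad\text{where }\epsilon_t\to0\text{ as }t\to\infty.
\end{equation}

\noindent\textit{Step 2: waves are expensive for $\sigma'$.} We claim that there is $\gamma>0$ such that
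\begin{equation}\label{eq:step2}
\mathcal F'(g)\le\phi'-\gamma
\end{equation}
whenever $g\in\mathcal C_1$ and $g(X,1)=xX+\psi(X+r)+z$ for some constants $r,z$.

By rotating the cylinder and subtracting a constant, we may take $r=z=0$. These functions form a compact set, on which $\mathcal F'$ is upper semicontinuous. So it suffices to rule out $\mathcal F'(g)=\phi'$.

In that case there is equality in \eqref{eq:jensen}. The mean gradient $(x,\bar y)$ of $g$ must then maximize $H\bar y-\sigma'(x,\bar y)$. Since $|x|<1$, Lemma \ref{lem:edge}(2) and symmetry show that $|\bar y|<1$. Equality in Jensen's inequality and strict convexity of $\sigma'$ now force $\nabla g=(x,\bar y)$ almost everywhere. This is impossible because $\psi$ is not constant.

\medskip\noindent\textit{Step 3: exchanging the blocks.} Choose $y'$ with $\phi'=Hy'-\sigma'(x,y')$. Define a Lipschitz function on $[0,1]\times[0,1+t]$ by
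$$G(X,Y)=\begin{cases}xX+y'Y&\text{if }Y\le1,\\ y'+g_t(X,Y-1)&\text{if }Y\ge1.\end{cases}$$
Let $\omega_0,\omega_1,\omega_2$ be the increments of $[G]_N$ on rows $0$, $N$ and $(1+t)N$. By Lemma \ref{lem:cyl}(1) and \eqref{eq:step1},
\begin{align*}
\big((T')^NT^{tN}\big)(\omega_0,\omega_2)&\ge(T')^N(\omega_0,\omega_1)\,T^{tN}(\omega_1,\omega_2)\\
&\ge\exp\big(N^2(\phi'+t\phi-\epsilon_t)-o(N^2)\big).
\end{align*}
By Theorem \ref{thm:YB}, the same entry equals
$$\sum_\omega T^{tN}(\omega_0,\omega)\,(T')^N(\omega,\omega_2).$$
This sum has at most $2^N$ terms. Apply Lemma \ref{lem:cyl}(2) to the largest term, using \eqref{eq:jensen} for its first factor and \eqref{eq:step2} for its second. The sum is then at most
$$\exp\big(N^2(t\phi+\phi'-\gamma)+o(N^2)\big).$$
Therefore $\gamma\le\epsilon_t$ for all large $t$, a contradiction.
\end{proof}

\begin{rem}
We have not excluded the possibility that $\sigma$ has a crease along the segment. This is the reason for taking a one-sided derivative and a nonnegative $\psi$: the bound \eqref{eq:cheap} is only needed for $q\ge0$.
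\end{rem}

\begin{thm}\label{thm:main}
If $a,b,c>0$ and $\Delta<1$, then $\sigma$ is strictly convex on $\Int(\Sl)$.
\end{thm}

\begin{proof}
If $0\le\Delta<1$, the weights $(1,1,\sqrt{2-2\Delta})$ have the same $\Delta$, so the claim follows from Theorem \ref{thm:iso} and Proposition \ref{prop:transfer}. If $\Delta<0$, then $c>\max(a,b)$. The height function then satisfies the FKG lattice condition, and strict convexity is the theorem of Lammers and Tassy \cite{LT}, extending \cite{She}.
\end{proof}

The converse is well known (see \cite{BS,Agg}), and we include a short proof.

\begin{prop}\label{prop:ferro}
If $\Delta\ge1$, then $\sigma$ is constant on a diagonal of $\Sl$.
\end{prop}

\begin{proof}
Reflecting one coordinate exchanges $a$ and $b$, so we may assume $a\ge b+c$. Fix the heights on the left and top sides of $\Lambda_n$. Fill in the box by choosing the lower right corner of each plaquette after the other three. The total weight of the available choices is always $a$ or $b+c$. Hence $P(0)\le\log a$, and so $\sigma\ge-\log a$ everywhere. Lemma \ref{lem:edge} gives equality at $\pm(1,1)$, and convexity gives equality between these two points.
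\end{proof}

\section{Limit shapes and Gibbs measures}\label{sec:cons}

\subsection{Uniqueness of the limit shape}

On the edges of $\Sl$ the surface tension is affine, so uniqueness of the minimizer needs one more argument. We use the perturbation in \cite[Proposition 7.10]{Gor}, which also appears in \cite{CSW}.

\begin{thm}\label{thm:shape}
Let $\Delta<1$, let $D$ be a bounded open set whose boundary has zero area, and let $k_N\to\varphi$. Then $I$ has a unique minimizer $g_*$ in $\mathcal A(\varphi)$. If $h$ is sampled from the six-vertex model on $\Omega_N(k_N)$, then for every $\epsilon>0$ there is $\gamma>0$ such that, for large $N$,
$$\mathbb P\Big(\max_{u\in ND\cap\Z^2}|h(u)/N-g_*(u/N)|>\epsilon\Big)\le e^{-\gamma N^2}.$$
\end{thm}

\begin{rem}
Domain wall boundary conditions are the case $D=(0,1)^2$ and $k_N(u)=|u_1-u_2|$.
\end{rem}

\begin{proof}
Let $g^-$ and $g^+$ be the least and greatest elements of $\mathcal A(\varphi)$, and let $U=\{g^-<g^+\}$. Outside the open set $U$ all members of $\mathcal A(\varphi)$ agree, so their gradients agree almost everywhere there.

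Given $p\in U$, the median of $g^-$, $g^+$ and a suitable constant belongs to $\mathcal A(\varphi)$ and is constant near $p$. Choose countably many such functions $g_j$, $j\ge1$, whose neighbourhoods of constancy cover $U$. Then $g_0=\sum_j2^{-j}g_j$ belongs to $\mathcal A(\varphi)$, and $\nabla g_0\in\Int(\Sl)$ almost everywhere on $U$.

Let $g$ be a minimizer. We claim that $\nabla g$ avoids the open edges almost everywhere on $U$. The difference quotients
$$\frac{\sigma(\nabla g+\delta(\nabla g_0-\nabla g))-\sigma(\nabla g)}{\delta}$$
are bounded above, and they decrease as $\delta\downarrow0$. At a point with no subgradient, a convex function has derivative $-\infty$ in the direction of any interior point \cite[Theorem 23.3]{Roc}. So by Lemma \ref{lem:edge}(2), the quotients tend to $-\infty$ at almost every point of $U$ where $\nabla g$ is in an open edge. If this set had positive area, monotone convergence would give $I(g+\delta(g_0-g))<I(g)$ for small $\delta$. This proves the claim.

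Now let $g'$ and $g''$ be minimizers. Their average $g$ is also a minimizer, and $\sigma$ is affine on the segment from $\nabla g'$ to $\nabla g''$ almost everywhere. Wherever these gradients differ, Theorem \ref{thm:main} puts their midpoint $\nabla g$ in an open edge. By the claim, $\nabla g'=\nabla g''$ almost everywhere, and hence $g'=g''$.

Finally, by lower semicontinuity, the infimum of $I$ over the compact set $\{g\in\mathcal A(\varphi):\|g-g_*\|_\infty\ge\epsilon/2\}$ exceeds $I(g_*)$. The probability bound follows from Proposition \ref{prop:ldp} and Corollary \ref{cor:vp}.
\end{proof}

\subsection{Corollaries for the free energy and ergodic Gibbs measures}

\begin{cor}\label{cor:gibbs}
If $\Delta<1$, then $P$ is continuously differentiable on $\R^2$. For every $s\in\Int(\Sl)$, the six-vertex model has a translation-invariant ergodic Gibbs measure of slope $s$.
\end{cor}

\begin{proof}
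The function $P$ is differentiable by Theorem \ref{thm:main} and Lemma \ref{lem:dual}, and a differentiable convex function is $C^1$.

Given $s$, let $\xi$ be a subgradient of $\sigma$ at $s$. Then $\partial P(\xi)=\{s\}$, so every ergodic equilibrium measure for $\xi$ has slope $s$. Such a measure is Gibbs by Theorem \ref{thm:LR}. The field does not affect its conditional laws, because the sum of the increments over a box is determined by the boundary values.
\end{proof}

\section{Open problems}\label{sec:open}

Corollary \ref{cor:gibbs} gives existence of ergodic Gibbs measures. The argument of Section \ref{sec:transfer} sees only macroscopic profiles, so it gives no information about uniqueness.

\begin{problem}
For $\Delta<1$, is the ergodic Gibbs measure of each interior slope unique?
\end{problem}

The property dual to strict convexity is differentiability of $\sigma$, which is tied to roughness of the height function. See \cite{DL} for the corresponding question in the planar XY model.

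\begin{problem}
Is $\sigma$ differentiable on $\Int(\Sl)$ when $0<\Delta<1$? Is its Hessian positive definite?
\end{problem}

When $\Delta>1$, the numbers $a^2,b^2,c^2$ never satisfy the triangle inequalities, so there is no starting point for our argument.

\begin{problem}
For $\Delta>1$, is $\sigma$ strictly convex outside the lens-shaped set of slopes described in \cite{BS,Agg}?
\end{problem}

\end{document}
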